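\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title[Sums of two smooth squares]{Non-negative smooth functions of one variable are sums of two smooth squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-negative $C^\infty$ function on an open interval is the sum of the squares of two $C^\infty$ functions. This settles a question for which a counterexample has long been attributed to P.~Cohen. More precisely, a non-negative H\"older function $f$ on $\R$ can be written as $|g|^2$ for one complex-valued $g$ satisfying $\|g\|_{C^{\beta/2}}\leq C(\beta)\|f\|_{C^\beta}^{1/2}$ for all $\beta>0$ at once. We also show that every smooth positive semidefinite matrix function of one variable equals $G^*G$ for a smooth square matrix $G$.
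\end{abstract}

\maketitle

\section{Introduction}

This article asks how much smoothness survives when a non-negative function $f$ of one variable is written as $f=|g|^2$ with $g$ complex-valued, that is, as a sum of two squares. We construct a single $g$ that has half the H\"older regularity of $f$, whatever that regularity is. In particular, $g$ is smooth when $f$ is.

Real square roots have no such property. The $C^1$ regularity that goes back to Glaeser \cite{Gl} cannot be improved in general, even for smooth $f$ \cite{BBCP}, and higher regularity requires additional hypotheses. Bony, Colombini and Pernazza \cite{BCP} impose vanishing conditions at the local minima of $f$. Ray and Schmidt-Hieber \cite{RS} assume the flatness inequalities $|f^{(j)}|^\beta\leq\kappa^jf^{\beta-j}$ for $1\leq j<\beta$, and obtain $\|\sqrt f\|_{C^{\beta/2}}\leq C(\beta)(\|f\|_{C^\beta}+\kappa)^{1/2}$.

The alternative is to allow several squares. Fefferman and Phong \cite{FP} showed that non-negative $C^{3,1}$ functions on $\R^n$ are finite sums of squares of $C^{1,1}$ functions. In one variable, Bony \cite{Bo} proved that a non-negative function with $2m$ continuous derivatives is a sum of two squares of functions with $m$ continuous derivatives, and he also treated H\"older classes (see the account in \cite{Mac}). His decomposition depends on $m$, which leaves open the smooth analogue of Hilbert's problem: is a non-negative $C^\infty$ function on the line a finite sum of squares of $C^\infty$ functions? The books \cite{Br} and \cite{BCR} attribute counterexamples to P.~Cohen, but none seems to have been published. The question is recorded as open by Pieroni \cite[Remark 5.1]{Pi} and by Korobenko and Sawyer \cite[Section 1]{KS1}, who point out that it is open even for functions with a single zero.

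Our main result shows that there is no counterexample. The H\"older norms in the statement are defined in Section \ref{sec.factors}.

\begin{thm}\label{thm.main}
Let $f:\R\to[0,\infty)$ belong to $C^{\beta_0}(\R)$ for some $\beta_0>0$. Then there is a function $g:\R\to\C$ such that $|g|^2=f$ and
\[
\|g\|_{C^{\beta/2}}\leq C(\beta)\|f\|_{C^\beta}^{1/2}
\]
for every $\beta>0$ with $f\in C^\beta(\R)$. The constant $C(\beta)$ depends only on $\beta$.
\end{thm}

\begin{cor}\label{cor.smooth}
Every non-negative $C^\infty$ function on an open interval or on the circle is the sum of the squares of two real $C^\infty$ functions.
\end{cor}

Thus the square root estimate of \cite{RS} holds on $\R$ without any flatness assumption, once $\sqrt f$ is multiplied by a suitable phase. For one fixed $\beta$, the existence of such a phase is Bony's theorem. What is new is that the same phase serves for all $\beta$. The exponent $\beta/2$ cannot be increased, as one sees from a function equal to $|x|^\beta$ near the origin with $\beta\notin2\mathbb N$. The number of squares cannot be reduced, by \cite{BBCP}. Endpoints must be excluded because of $f(x)=x$ on $[0,1]$, and the corollary fails in two variables for any number of squares (Proposition \ref{prop.plane}).

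Sums of squares of matrix functions arise when a degenerate second order operator is to be written in terms of vector fields. Korobenko and Sawyer \cite{KS2} obtained $C^{2,\delta}$ decompositions, in any number of variables, under structural assumptions on the entries. In one variable we prove that positivity is enough: every smooth positive semidefinite matrix function is $G^*G$ for a smooth square matrix $G$ (Theorem \ref{thm.matrix}). This is a $C^\infty$ counterpart of the matrix Fej\'er--Riesz theorem.

As in \cite{FP,Bo}, the proof works at a scale on which $f$ is close to a polynomial. We let the degree of this polynomial vary from point to point. A preparation lemma gives a local root with the sharp bound in every H\"older class, but with constants depending on the degree. The degree is selected in such a way that the logarithmic convexity of the H\"older norms absorbs these constants.

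\section{Complex square roots}\label{sec.factors}

\subsection{Definitions and standard estimates}

As in \cite{RS}, $\lfloor s\rfloor$ is the integer with $s-1\leq\lfloor s\rfloor<s$, and we put $\lceil s\rceil=\lfloor s\rfloor+1$. Functions may be matrix-valued, in which case $|\cdot|$ is the operator norm. For an interval $I$ and $s>0$, set
\[
|h|_{0,I}=\sup_I|h|,\qquad
|h|_{s,I}=\sup_{x\neq y\in I}\frac{|h^{(\lfloor s\rfloor)}(x)-h^{(\lfloor s\rfloor)}(y)|}{|x-y|^{s-\lfloor s\rfloor}}.
\]
We omit $I$ when $I=\R$, and $C^s(\R)$ is the space with norm $\|h\|_{C^s}=|h|_0+|h|_s$. For compact $I$ we use the norm
\[
\|h\|_{s,I}=|h|_{0,I}+|I|^s|h|_{s,I},
\]
which is invariant under affine changes of variable and does not increase under restriction. Smooth means $C^\infty$. If $h$ is smooth, then $|h^{(n)}|_{s,I}=|h|_{s+n,I}$ for all $s\geq0$. Moreover, if $I$ is cut into finitely many intervals, $|h|_{s,I}$ is at most the sum of the seminorms on the pieces.

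We use the interpolation, product and composition inequalities \cite[Appendix A]{Ho}:
\begin{align}
\|h\|_{(1-\vartheta)s+\vartheta t,I}&\leq C\|h\|_{s,I}^{1-\vartheta}\|h\|_{t,I}^{\vartheta},\qquad 0\leq s\leq t,\ \ 0\leq\vartheta\leq1,\label{eq.interp}\\
\|h_1h_2\|_{s,I}&\leq C\big(|h_1|_{0,I}\|h_2\|_{s,I}+\|h_1\|_{s,I}|h_2|_{0,I}\big),\label{eq.prod}\\
\|\Phi\circ h\|_{s,I}&\leq C\big(1+\|h\|_{s,I}\big).\label{eq.comp}
\end{align}
In \eqref{eq.comp}, $h$ takes values in a fixed compact subset of a Euclidean space, near which $\Phi$ is smooth. The constants do not depend on $h,h_1,h_2$ or $I$. Inequality \eqref{eq.interp} also holds for the norms $\|\cdot\|_{C^s}$, with a constant depending only on an upper bound for $t$. This uniformity comes from the usual proof, in which $h$ is split into a remainder and a convolution with a dilate of one fixed kernel having enough vanishing moments.

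Let $A$ be a function with values in the positive semidefinite Hermitian $d\times d$ matrices. A \emph{factor} of $A$ on an interval is a smooth $d\times d$ matrix function $G$ with $G^*G=A$ there. For $d=1$, this is a smooth complex square root. Every factor satisfies $|G|=|A|^{1/2}$.

\subsection{Basic properties}

Two factors of the same function can be joined with no loss in any H\"older norm.

\begin{lem}\label{lem.glue}
Let $G_0,G_1$ be factors of $A$ on a compact interval $I$. There is a factor $G$ on $I$, equal to $G_0$ near the left endpoint and to $G_1$ near the right endpoint, such that
\[
\|G\|_{s,I}\leq C(d,s)\big(\|G_0\|_{s,I}+\|G_1\|_{s,I}\big)\qquad\text{for all }s>0.
\]
\end{lem}

\begin{proof}
We use induction on $d$. We may assume that $A\not\equiv0$, and then that $I=[0,1]$ and $\max|A|=|A(x_0)|=1$. After multiplying both factors on the right by the same constant unitary matrix, $|G_\nu(x_0)e_1|=1$ for $\nu=0,1$. Put $N_s=\|G_0\|_{s,I}+\|G_1\|_{s,I}\geq2$.

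Let $J\subset I$ be the largest interval containing $x_0$ on which $|G_\nu-G_\nu(x_0)|\leq1/4$ for both $\nu$. We claim that $1\leq C|J|^sN_s$. This is clear if $J=I$. Otherwise the value $1/4$ is attained at an endpoint of $J$. Hence $1/4\leq|J|^sN_s$ for $s\leq1$, while for $s>1$ we get $1/4\leq|J|N_1\leq C|J|N_s^{1/s}$ from \eqref{eq.interp}. The claim gives $\|G_\nu\|_{s,J}\leq C|J|^sN_s$. It is therefore enough to prove the lemma on $J$ and to extend the result by $G_0$ and $G_1$. Rescaling, we may assume that $J=I$.

Choose Hermitian matrices $\Theta_\nu$ with $|\Theta_\nu|\leq\pi$ such that $c_\nu=e^{i\Theta_\nu}G_\nu e_1$ satisfies $c_\nu(x_0)=e_1$. Then $|c_\nu-e_1|\leq1/4$ on $I$. For $|c-e_1|<1$, let $W(c)$ be the inverse of the unitary matrix obtained from $c,e_2,\dots,e_d$ by the Gram--Schmidt process. The map $W$ is smooth, $W(e_1)=\Id$ and $W(c)c=|c|e_1$. Fix a smooth $\chi:I\to[0,1]$ that vanishes near the endpoints and equals $1$ on the middle third $I'$, and set
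\[
\widetilde G_\nu=W\big(e_1+\chi\cdot(c_\nu-e_1)\big)\,e^{i\chi\Theta_\nu}\,G_\nu.
\]
This is a factor of $A$ that equals $G_\nu$ near the endpoints, and $\|\widetilde G_\nu\|_{s,I}\leq CN_s$ by \eqref{eq.comp}. On $I'$, its first column is $A_{11}^{1/2}e_1\neq0$. Hence
\[
\widetilde G_\nu=\begin{pmatrix}A_{11}^{1/2}&A_{11}^{-1/2}(A_{12},\dots,A_{1d})\\0&H_\nu\end{pmatrix}\quad\text{on }I',\qquad H_0^*H_0=H_1^*H_1.
\]
For $d=1$ the two functions agree on $I'$. For $d>1$ we join $H_0$ to $H_1$ on $I'$ by induction, keeping the other entries. Using $\widetilde G_0$ to the left of $I'$ and $\widetilde G_1$ to its right gives $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.smooth}]
By Theorem \ref{thm.main}, a non-negative smooth function on $\R$ that is bounded together with all its derivatives has a factor. On an open interval, choose an increasing sequence $(t_n)_{n\in\mathbb Z}$ tending to the two ends. Multiplying $f$ by a cutoff gives a factor $g_n$ in a neighbourhood of $[t_n,t_{n+1}]$, and Lemma \ref{lem.glue} joins $g_{n-1}$ to $g_n$ near $t_n$. If $f$ is $1$-periodic, take a factor $g$ on $\R$ and join $g(\cdot+1)$ to $g$ on $[0,1]$. The result extends to a periodic factor. In both cases, take real and imaginary parts.
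\end{proof}

The next result reduces global estimates to local ones. It assumes no relation between the lengths of the different intervals.

\begin{prop}\label{prop.patch}
Let $A$ be defined on $\R$ and let $N_s$, $s>0$, be positive numbers. Suppose that each $x\in\R$ is the midpoint of a compact interval $I_x$, $0<|I_x|\leq1$, on which $A$ has a factor $G_x$ with
\begin{equation}\label{eq.local}
\|G_x\|_{s,I_x}\leq N_s|I_x|^s\qquad\text{for all }s>0.
\end{equation}
Then $A$ has a factor $G$ on $\R$ with $|G|_s\leq C(d,s)N_s$ for all $s>0$.
\end{prop}

\begin{proof}
Call a closed dyadic interval $Q$ admissible if its concentric triple $3Q$ lies in some $I_y$. Admissible intervals have bounded length, and all sufficiently short dyadic intervals meeting a given compact set are admissible. The maximal admissible intervals therefore form a locally finite tiling of $\R$. Adjacent tiles $Q,Q'$ satisfy $|Q'|\geq|Q|/2$, since otherwise the triple of the parent of $Q'$ would lie in $3Q$.

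For each tile $Q$, choose $y$ with $3Q\subset I_y$ and let $G_Q$ be the restriction of $G_y$ to $3Q$. Then $|G_Q|_{s,3Q}\leq N_s$. Let $x$ be the midpoint of $Q$. As the parent of $Q$ is not admissible, $|I_x|<7|Q|$, so that $J=I_x\cap3Q$ has length at least $3|I_x|/7$. On $J$ we have $|G_Q|=|G_x|\leq N_s|I_x|^s$. Thus $\|G_Q\|_{s,J}\leq CN_s|J|^s$, and \eqref{eq.interp} gives $|G_Q^{(l)}(x)|\leq CN_s|Q|^{s-l}$ for $0\leq l<s$. By Taylor's formula,
\[
\|G_Q\|_{s,3Q}\leq CN_s|Q|^s.
\]

For adjacent tiles $Q,Q'$, join $G_Q$ and $G_{Q'}$ by Lemma \ref{lem.glue} on the interval of length $\frac12\min(|Q|,|Q'|)$ centred at their common endpoint. These intervals are disjoint. We obtain a factor $G$ on $\R$ with $\|G\|_{s,Q}\leq CN_s|Q|^s$ for every tile $Q$.

This gives the required H\"older inequality for points $x\in Q$ and $y\in Q'$ whenever the two tiles are equal or adjacent. In the remaining case $|x-y|\geq\frac12\max(|Q|,|Q'|)$, and with $l=\lfloor s\rfloor$,
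\[
|G^{(l)}(x)|+|G^{(l)}(y)|\leq CN_s\big(|Q|^{s-l}+|Q'|^{s-l}\big)\leq CN_s|x-y|^{s-l}.\qedhere
\]
\end{proof}

\subsection{Matrix functions and functions of two variables}

A family of smooth functions on an interval is called \emph{bounded} if, for each $n\geq0$, the $n$th derivatives of its members are uniformly bounded. The following theorem is proved at the end of Section \ref{sec.proofs}.

\begin{thm}\label{thm.matrix}
Let $A$ be a smooth positive semidefinite Hermitian $d\times d$ matrix function on an open interval or on the circle. Then $A=G^*G$ for a smooth $d\times d$ matrix function $G$. If $A$ ranges over a bounded family on $\R$, then $G$ can be chosen in a bounded family.
\end{thm}

If $A$ is real, the real and imaginary parts of the rows of $G$ give $A=\sum_{l=1}^{2d}X_lX_l^T$ with smooth real vectors $X_l$. Nothing is assumed about the rank or the eigenvalues of $A$. For $d\geq2$, our proof does not give the sharp exponent of Theorem \ref{thm.main}.

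These results are special to one variable. Counterexamples in higher dimensions are given in \cite{BBCP}, and the familiar rescaling of a non-negative polynomial already works in the plane. We include the argument for completeness.

\begin{prop}\label{prop.plane}
There is a smooth $f\geq0$ on $\R^2$ that is not a finite sum of squares of smooth functions in any neighbourhood of the origin.
\end{prop}

\begin{proof}
Motzkin's polynomial $P(y)=y_1^4y_2^2+y_1^2y_2^4-3y_1^2y_2^2+1$ is non-negative and lies outside the closed cone of sums of squares of polynomials of degree at most three (see \cite{Re}). Take smooth cutoffs $\theta_n\geq0$ with disjoint supports shrinking to the origin, such that $\theta_n=1$ near a point $x_n$. Put
\[
f(x)=\sum_n\lambda_n^2\,\theta_n(x)\,r_n^6P\big((x-x_n)/r_n\big).
\]
The polynomials $r^6P(\cdot/r)$, $0<r\leq1$, have bounded coefficients. We can therefore fix $\lambda_n>0$ so that $f$ is smooth for every choice of $r_n\in(0,1]$. Choose $r_n$ so that $r_n/\lambda_n\to0$ and $\theta_n=1$ on the disc of radius $r_n$ about $x_n$.

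Suppose that $f=|g|^2$ near the origin, with $g$ smooth and vector-valued. For large $n$, the function $h_n(y)=g(x_n+r_ny)/(\lambda_nr_n^3)$ satisfies $|h_n|^2=P$ on the unit disc, and its fourth derivatives are $O(r_n/\lambda_n)$. The cubic Taylor polynomials $T_n$ of $h_n$ then satisfy $|T_n|^2\to P$, a contradiction.
\end{proof}

\section{Proofs of Theorems \ref{thm.main} and \ref{thm.matrix}}\label{sec.proofs}

Four lemmas lead to the local factors required by Proposition \ref{prop.patch}. We first need a way to evaluate a function at a complex point, and use an almost analytic extension of the kind found in Mather's treatment of the preparation theorem \cite{Ma}.

Fix a real $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$, and define a Schwartz function $\phi$ by $\int\phi(t)e^{it\xi}\,dt=\chi(\xi)e^{-\xi}$. Then $\int t^n\phi(t)\,dt=i^n$ for all $n\geq0$, and $\overline{\phi(t)}=\phi(-t)$. For $z=a+ib$ and continuous $h$ of polynomial growth, put
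\[
\Lambda_zh=\int h(a+bt)\phi(t)\,dt.
\]
This is continuous in $z$ and equals $h(z)$ if $z$ is real or $h$ is a polynomial. If $h$ is real, then $\Lambda_{\bar z}h=\overline{\Lambda_zh}$. Let $s>0$ and let $P$ be the Taylor polynomial of $h$ at $a$ of degree $\lfloor s\rfloor$. Since $|h-P|\leq|h|_s|x-a|^s$, we have
\begin{align}
|\Lambda_zh-P(z)|&\leq C(s)|h|_s|b|^s,\label{eq.eval}\\
\big|\Lambda_z\big((x-z)^nh\big)\big|&\leq C(s,n)|h|_s|b|^{s+n},\qquad n=1,2,\dots\label{eq.eval2}
\end{align}

\begin{lem}\label{lem.div}
Let $h$ be smooth on $\R$ with $|h|_s<\infty$, and let $z=a+ib$ with $b\neq0$. Then
\begin{align}
\Big|\frac h{x-z}\Big|_{s-1}&\leq C(s)\big(|h|_s+|b|^{-s}|\Lambda_zh|\big),&&s\geq1,\label{eq.div1}\\
\Big|\frac h{|x-z|^2}\Big|_{s-2}&\leq C(s)\big(|h|_s+|b|^{-s}(|\Lambda_zh|+|\Lambda_{\bar z}h|)\big),&&s\geq2.\label{eq.div2}
\end{align}
\end{lem}

\begin{proof}
By the substitution $x=a+bt$, we may assume that $z=i$. Write $s=n+\alpha$ with $n=\lfloor s\rfloor$, and $h=P+R$ with $P$ as in \eqref{eq.eval}. Then
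\[
\frac h{x-i}=\frac{P-P(i)}{x-i}+\frac{P(i)}{x-i}+\frac R{x-i}.
\]
The seminorm $|\cdot|_{s-1}$ vanishes on the first term, and the second term is controlled by \eqref{eq.eval}. For the third, we have $|R^{(l)}(x)|\leq|h|_s|x|^{s-l}$ when $l\leq n$. This suffices if $s=1$. If $s>1$, it shows that the $n$th derivative of $R/(x-i)$ is bounded by $C|h|_s(1+|x|)^{\alpha-1}$. The integral of this bound over an interval of length $r$ is at most $C|h|_sr^\alpha$, which proves \eqref{eq.div1}.

Now let $h_1=h/(x-i)$. From $2ih_1=(x+i)h_1-h$ and \eqref{eq.eval2} we get $|\Lambda_{-i}h_1|\leq C|h_1|_{s-1}+|\Lambda_{-i}h|$. Applying \eqref{eq.div1} to $h_1$ at the point $-i$, with exponent $s-1$, gives \eqref{eq.div2}.
\end{proof}

The next lemma is the key step. Division by $|p|^2$ costs $2j$ derivatives, but $j$ of them are recovered in $p\sqrt u$, and the same polynomial $p$ works for every exponent.

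\begin{lem}\label{lem.prep}
For each integer $j\geq0$ there is $\delta_j>0$ with the following property. Let $f>0$ be smooth on $\R$ with $|f-x^{2j}|_{2j}\leq\delta_j$. Then $f=|p|^2u$, where $p$ is a monic polynomial of degree $j$ without real roots, $1/2\leq u\leq3/2$, and for all $\tau\geq0$,
\begin{equation}\label{eq.prep}
|u|_\tau\leq C(j,\tau)|f|_{\tau+2j},\qquad
\big|p\sqrt u\big|_{\tau+j,[-1,1]}\leq C(j,\tau)\big(1+|f|_{\tau+2j}\big).
\end{equation}
\end{lem}

\begin{proof}
We choose non-real points $z_1,\dots,z_j$ successively. Write
\[
q_T=\prod_{\nu\in T}(x-z_\nu),\qquad f_l=f/|q_{\{1,\dots,l\}}|^2.
\]
We shall arrange that for $0\leq l\leq j$, with $m=2(j-l)$,
\begin{align}
|f_l-x^m|_m&\leq C(j)\delta_j,\label{eq.ind1}\\
|q_Tf_l|_{\tau+|T|}&\leq C(j,\tau)|f|_{\tau+2l}\qquad\text{for all }\tau\geq0,\ T\subset\{1,\dots,l\}.\label{eq.ind2}
\end{align}
Both statements hold for $l=0$. Assume them for some $l<j$, so that $m\geq2$.

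\emph{Choice of the next root.} Expand $f_l-x^m$ at the origin to degree $m-1$. By \eqref{eq.ind1} and the inequality $|a+bt|\leq|z|(1+|t|)$,
\[
|\Lambda_zf_l-z^m|\leq C(j)\delta_j|z|^m+O(|z|^{m-1})\qquad\text{as }|z|\to\infty.
\]
If $\delta_j$ is small, $z^{-m}\Lambda_zf_l$ thus has positive real part for large $|z|$. On the real axis, $\Lambda_zf_l=f_l(z)>0$. It follows that $z\mapsto\Lambda_zf_l$ has winding number $m/2\neq0$ along the boundary of a large upper half-disc. It therefore vanishes at some $w=a+ib$ with $b>0$. Since $f_l$ is real, $\Lambda_{\bar w}f_l=0$ as well. Put $z_{l+1}=w$.

\emph{Proof of \eqref{eq.ind1} for $l+1$.} Let $P$ be the monic polynomial of degree $m-2$ for which $x^m-|x-w|^2P$ is affine. The function $h=f_l-|x-w|^2P$ satisfies $\Lambda_wh=\Lambda_{\bar w}h=0$ and $|h|_m=|f_l-x^m|_m$. By \eqref{eq.div2},
\[
|f_{l+1}-x^{m-2}|_{m-2}=|f_{l+1}-P|_{m-2}\leq C(j)\delta_j.
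\]

\emph{Proof of \eqref{eq.ind2} for $l+1$.} Fix $\tau\geq0$ and $T\subset\{1,\dots,l\}$. Put $s=\tau+2+|T|$ and $N=|f|_{\tau+2l+2}$, which we may assume to be finite. Multiply the identity
\[
q_T(w)=\sum_{S\subset T}(w-x)^{|T|-|S|}q_S(x)
\]
by $f_l(x)$ and apply $\Lambda_w$. The left-hand side gives zero. By \eqref{eq.eval2} and by \eqref{eq.ind2} with $\tau+2$ in place of $\tau$,
\[
|\Lambda_w(q_Tf_l)|\leq Cb^s\sum_{S\subsetneq T}|q_Sf_l|_{\tau+2+|S|}\leq CNb^s.
\]
The same holds at $\bar w$, and $|q_Tf_l|_s\leq CN$ by \eqref{eq.ind2}. Lemma \ref{lem.div} now gives the required bounds for
\[
q_Tf_{l+1}=\frac{q_Tf_l}{|x-w|^2}\qquad\text{and}\qquad q_{T\cup\{l+1\}}f_{l+1}=\frac{q_Tf_l}{x-\bar w}.
\]
This completes the induction.

\emph{The square root.} Set $p=q_{\{1,\dots,j\}}$ and $u=f_j$. For small $\delta_j$, \eqref{eq.ind1} gives $|u-1|\leq1/2$, and \eqref{eq.ind2} contains the first bound in \eqref{eq.prep}. For any smooth $h$, Leibniz's rule reads
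\begin{equation}\label{eq.leib}
(q_Th)^{(|T|)}=\sum_{S\subset T}\frac{|T|!}{|S|!}\,q_Sh^{(|S|)}.
\end{equation}
Put $v_S=q_Su^{(|S|)}$, so that $v_\emptyset=u$. From \eqref{eq.ind2} and \eqref{eq.leib}, by induction on $|S|$,
\[
|v_S|_\tau\leq C(j,\tau)|f|_{\tau+2j}\qquad\text{for all }\tau\geq0.
\]
In particular, $|v_S|_0\leq C(j)$. Fa\`a di Bruno's formula, written as a sum over the partitions $\mathcal P$ of the set $T$, gives
\[
q_T\cdot(\sqrt u)^{(|T|)}=\sum_{\mathcal P}c_{|\mathcal P|}\,u^{1/2-|\mathcal P|}\prod_{S\in\mathcal P}v_S
\]
with numerical constants $c_n$. By \eqref{eq.leib} with $h=\sqrt u$, the derivative $(p\sqrt u)^{(j)}$ is therefore a fixed smooth function of $(v_S)_S$. The second bound in \eqref{eq.prep} follows from \eqref{eq.comp}.
\end{proof}

A positive function close to a polynomial can be brought into this form by a bounded change of scale. Write $I_0=[-1,1]$ in the next two lemmas and their applications. Fix a smooth $\theta:\R\to[0,1]$ that is supported in $(-1,1)$ and equals $1$ on $[-1/2,1/2]$.

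\begin{lem}\label{lem.zoom}
For each integer $k\geq1$ there are $\varepsilon_k,c_k\in(0,1)$ with the following property. Let $F$ be smooth on $I_0$ with
\begin{equation}\label{eq.normal}
F>0,\qquad\max_{I_0}F=1,\qquad|F|_{\gamma,I_0}\leq\varepsilon_k\ \text{ for some }\gamma\in(k-1,k].
\end{equation}
Then $\|F\|_{l,I_0}\leq C(k)$ for all integers $0\leq l<k$. Moreover, there are an integer $0\leq j<k/2$ and numbers $\rho\in[c_k,1]$, $\lambda\in[c_k,1/c_k]$ such that
\[
\widetilde F(x)=\theta(x)\lambda^{-1}F(\rho x)+(1-\theta(x))x^{2j}
\]
satisfies the hypotheses of Lemma \ref{lem.prep}.
\end{lem}

\begin{proof}
Let $\eta=\eta(k)\in(0,1)$ be small and put $\varepsilon_k=\eta^{2k^2+1}/(2k)$. Write the Taylor expansion at $0$ as $F=\sum_{l<k}a_lx^l+R$. Then $|R^{(l)}|\leq\varepsilon_k\leq1/2$ on $I_0$ for $l<k$. Hence $1/(2k)\leq\max_l|a_l|\leq C(k)$, and the first assertion follows.

For $\nu\geq0$, let $m(\nu)$ be the smallest $l$ that maximizes $|a_l|\eta^{\nu l}$. This is non-increasing in $\nu$ and takes at most $k$ values. There is thus an odd $\nu<2k$ with $m(\nu-1)=m(\nu+1)=:m$. Put $\rho=\eta^\nu$ and $\lambda=|a_m|\rho^m$. Using maximality at $\nu-1$ for $l>m$, and at $\nu+1$ for $l<m$, we find
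\[
|a_l|\rho^l\leq\eta\lambda\quad(l\neq m),\qquad\eta^{2k^2}/(2k)\leq\lambda\leq C(k).
\]
Consequently $\lambda^{-1}F(\rho x)-\operatorname{sign}(a_m)x^m$ and its derivatives up to order $m$ are bounded by $C(k)\eta$ on $I_0$, with $C(k)$ independent of $\eta$. For small $\eta$, positivity at $x=\pm1$ forces $a_m>0$ and $m=2j$. Finally, $\widetilde F>0$ and $|\widetilde F-x^{2j}|_{2j}\leq C(k)\eta$, which is at most $\delta_j$ if $\eta$ is small enough.
\end{proof}

\begin{lem}\label{lem.local}
If $F$ satisfies \eqref{eq.normal}, then for some $\rho\in[c_k,1]$ it has a factor $g$ on $J=[-\rho/2,\rho/2]$ such that
\begin{equation}\label{eq.loc1}
\|g\|_{s,J}^2\leq C(k,s)\|F\|_{2s,I_0}\qquad\text{for all }s>0.
\end{equation}
In particular, there is $\Gamma_k$, depending only on $k$, such that
\begin{equation}\label{eq.loc2}
\rho^{-k}\|g\|_{n,J}^2\leq\Gamma_k\qquad\text{for all integers }1\leq n<k/2.
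\end{equation}
\end{lem}

\begin{proof}
Write $\widetilde F=|p|^2u$ by Lemmas \ref{lem.zoom} and \ref{lem.prep}, and put $\tilde g=p\sqrt u$. Then $|\tilde g|_{0,I_0}\leq C(k)$. By \eqref{eq.prod} and $\|F\|_{t,I_0}\geq1$, we have $|\widetilde F|_t\leq C(k,t)\|F\|_{t,I_0}$ for $t\geq2j$. For $s\geq j$, \eqref{eq.prep} and \eqref{eq.interp} now give
\[
\|\tilde g\|_{s,I_0}^2\leq C\|F\|_{s+j,I_0}^2\leq C\|F\|_{2j,I_0}\|F\|_{2s,I_0}\leq C\|F\|_{2s,I_0},
\]
where the last step uses $2j<k$. For $s<j$, we have $\|\tilde g\|_{s,I_0}\leq C\|\tilde g\|_{j,I_0}\leq C$. Thus $g(x)=\sqrt\lambda\,\tilde g(x/\rho)$ satisfies \eqref{eq.loc1}. The bound \eqref{eq.loc2} follows because $\|F\|_{2n,I_0}\leq C(k)$ when $2n<k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Suppose first that $f$ is smooth, strictly positive, and bounded together with all its derivatives. Let $L_k$ be a constant such that
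\begin{equation}\label{eq.convex}
\|h\|_{C^{(\beta+\gamma)/2}}^2\leq L_k\|h\|_{C^\beta}\|h\|_{C^\gamma}\qquad\text{whenever }0<\beta\leq\gamma\leq k.
\end{equation}
Fix an increasing sequence $1=K_0<K_1<K_2<\cdots$, independent of $f$, with
\begin{equation}\label{eq.K}
K_k\geq2/\varepsilon_k,\qquad K_k\geq2\cdot4^kL_k\Gamma_kK_{k-1}^2\qquad(k\geq1).
\end{equation}

\emph{Choice of scale and degree.} Fix $x\in\R$ and define
\[
E(r)=\inf_{\beta>0}K_{\lceil\beta\rceil}\|f\|_{C^\beta}r^\beta,\qquad M(r)=\max_{[x-r,x+r]}f.
\]
We have $M(1)<E(1)$, whereas $M(r)\geq f(x)>E(r)$ for small $r$. Let $r$ be the largest of $1/2,1/4,\dots$ for which $M(r)\geq E(r)$. Write $M=M(r)$ and
\[
\omega_\beta=\|f\|_{C^\beta}r^\beta/M.
\]
Since $E(r)<2M$, there is $\gamma>0$ such that, with $k=\lceil\gamma\rceil$,
\begin{equation}\label{eq.upper}
\omega_\gamma\leq2/K_k.
\end{equation}
Since $M\leq M(2r)<E(2r)$, we also have
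\begin{equation}\label{eq.lower}
\omega_\beta\geq2^{-\beta}/K_{\lceil\beta\rceil}\qquad\text{for all }\beta>0.
\end{equation}
By \eqref{eq.upper} and \eqref{eq.K}, the function $F(t)=f(x+rt)/M$ satisfies \eqref{eq.normal}. Take $\rho$, $J$ and the factor $g$ from Lemma \ref{lem.local}. Then $g_x=\sqrt M\,g((\cdot-x)/r)$ is a factor of $f$ on the interval $I_x=x+rJ$, and
\begin{equation}\label{eq.cost}
|I_x|^{-2s}\|g_x\|_{s,I_x}^2=\frac{\rho^{-2s}\|g\|_{s,J}^2}{\omega_{2s}}\,\|f\|_{C^{2s}}.
\end{equation}
We claim that the fraction is at most a constant $C(s)$, whatever the value of $k$.

\emph{The case $k<2s+3$.} By \eqref{eq.loc1}, the numerator is at most $C(k,s)(1+\omega_{2s})$. Only finitely many $k$ occur in this case, so the claim follows from \eqref{eq.lower}.

\emph{The case $k\geq2s+3$.} Here $n=\lceil s\rceil$ satisfies $n<k/2$. By \eqref{eq.interp} and \eqref{eq.loc2}, the numerator is at most $C(s)\Gamma_k$. The midpoint $\mu=(2s+\gamma)/2$ satisfies $\mu\leq k-1$. Hence \eqref{eq.lower}, \eqref{eq.convex} and \eqref{eq.upper} give
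\[
\frac1{4^kK_{k-1}^2}\leq\omega_\mu^2\leq L_k\,\omega_{2s}\,\omega_\gamma\leq\frac{2L_k}{K_k}\,\omega_{2s}.
\]
By \eqref{eq.K}, $\omega_{2s}\geq\Gamma_k$, and the claim follows.

Thus \eqref{eq.local} holds with $N_s=C(s)\|f\|_{C^{2s}}^{1/2}$. Proposition \ref{prop.patch} provides a factor on $\R$ with the required seminorm bounds, and its supremum norm is $|f|_0^{1/2}$.

\emph{Approximation.} Now let $f\not\equiv0$ be as in the theorem. Put $f_n=f*\psi_n+|f|_0/n$, where $(\psi_n)$ is a sequence of standard non-negative mollifiers. The case already treated applies to $f_n$, and $\|f_n\|_{C^\beta}\leq2\|f\|_{C^\beta}$ for every $\beta$. The resulting factors $g_n$ are bounded in $C^{\beta_0/2}(\R)$, so a subsequence converges locally uniformly to some $g$ with $|g|^2=f$. For any $\beta$ with $f\in C^\beta(\R)$, this same subsequence is bounded in $C^{\beta/2}(\R)$ by $C(\beta)\|f\|_{C^\beta}^{1/2}$. By the Arzel\`a--Ascoli theorem, the bound passes to $g$.
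\end{proof}

For matrices we take a Schur complement and then remove the denominator that this creates. The removal step is modelled on the algebraic treatment of positive semidefinite polynomial matrices (cf.\ \cite{Dj,CLR}), with $\Lambda_z$ in place of evaluation at $z$.

\begin{lem}\label{lem.remove}
Let $A$ and $G$ range over bounded families of $d\times d$ matrix functions on $\R$, and suppose that $G^*G=|x-z|^2A$ for some $z\notin\R$. Then $A$ has a factor in a bounded family that does not depend on $z$.
\end{lem}

\begin{proof}
Write $z=a+ib$. If $|b|\geq1$, take $G/(x-z)$. Otherwise, put $X=\Lambda_zG$, $Y=\Lambda_{\bar z}G$ and $\kappa=|Y^*X|$. For $n\geq1$, let $P$ and $R$ be the Taylor polynomials of $G$ and $A$ at $a$ of degree $n-1$. The polynomial
\[
\zeta\mapsto P(\bar\zeta)^*P(\zeta)-(\zeta-z)(\zeta-\bar z)R(\zeta)
\]
is divisible by $(\zeta-a)^n$ and has bounded coefficients in powers of $\zeta-a$. Evaluating at $z$ gives $|P(\bar z)^*P(z)|\leq C_n|b|^n$. Together with \eqref{eq.eval}, this shows that
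\begin{equation}\label{eq.kappa}
\kappa\leq C_n|b|^n\qquad\text{for every }n\geq1.
\end{equation}

Let $\Pi$ be the spectral projection of $XX^*$ associated with $[0,\kappa]$. Then $|\Pi X|^2\leq\kappa$. Also $XX^*\geq\kappa'(\Id-\Pi)$ for some $\kappa'>\kappa$, so that
\[
|(\Id-\Pi)Y|^2\leq|X^*Y|^2/\kappa'\leq\kappa.
\]
Define
\[
\widehat G=\frac{\Pi G}{x-z}+\frac{(\Id-\Pi)G}{x-\bar z}.
\]
Since $\Pi$ is an orthogonal projection, $\widehat G^*\widehat G=G^*G/|x-z|^2=A$. By \eqref{eq.div1}, $|\widehat G|_{n-1}\leq C(|G|_n+|b|^{-n}\sqrt\kappa)$ for every $n\geq1$. This is bounded, by \eqref{eq.kappa} with $2n$ in place of $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.matrix}]
It suffices to prove the assertion about bounded families, since the rest then follows as in the proof of Corollary \ref{cor.smooth}. We use induction on $d$, the case $d=1$ being contained in Theorem \ref{thm.main}. Replacing $A$ by $A+\Id/n$ and passing to a limit, we may assume that all members of the family are positive definite. Let $|A|_n\leq B_n$ for all $n\geq0$.

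\emph{Choice of scale and degree.} Let $K_k\geq2(1+B_0+B_k/\varepsilon_k)$, $k\geq1$, be a new sequence, to be specified below. Fix $A$ and $x\in\R$. Put $E(r)=\inf_{k\geq1}K_kr^k$, and let $M(r)$ be the largest value of a diagonal entry of $A$ on $[x-r,x+r]$. As before, take the largest $r\in\{1/2,1/4,\dots\}$ with $M:=M(r)\geq E(r)$. There is then an integer $k$ such that
\begin{equation}\label{eq.mscale}
K_kr^k\leq2M,\qquad M\leq K_l(2r)^l\quad\text{for all }l\geq1.
\end{equation}
The function $\widehat A(t)=A(x+rt)/M$ satisfies $|\widehat A|\leq d$ on $[-1,1]$, and $|\widehat A|_n\leq2B_n/K_k\leq B_n$ for $n\geq k$. By \eqref{eq.interp}, it lies in a bounded family on $[-1,1]$. This family, like those in the next step, depends only on $k$, $d$ and $(B_n)$, and not on the sequence $(K_l)$. After permuting the coordinates, the entry $F=\widehat A_{11}$ satisfies \eqref{eq.normal} with $\gamma=k$.

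\emph{The local factor.} With $j,\rho,\lambda$ from Lemma \ref{lem.zoom}, define
\[
\widetilde A(t)=\theta(t)\lambda^{-1}\widehat A(\rho t)+(1-\theta(t))t^{2j}\Id=\begin{pmatrix}\widetilde F&v\\v^*&D\end{pmatrix}.
\]
Lemma \ref{lem.prep} gives $\widetilde F=|p|^2u$, with $u\geq1/2$ in a bounded family on $\R$. The roots of $p$ are bounded, because $p$ is monic and $|p|^2\leq2\widetilde F\leq C(k)$ on $[-1,1]$. The matrix $\theta^2(\widetilde FD-v^*v)$ is positive semidefinite of size $d-1$ and lies in a bounded family. By induction it equals $H^*H$, with $H$ in a bounded family. Then
\[
G_0=u^{-1/2}\begin{pmatrix}\theta\widetilde F&\theta v\\0&H\end{pmatrix}
\]
lies in a bounded family and satisfies $G_0^*G_0=|p|^2\theta^2\widetilde A$. For every monic divisor $q$ of $p$, the function $|q|^2\theta^2\widetilde A$ also lies in a bounded family. Applying Lemma \ref{lem.remove} once for each root of $p$, we obtain a factor of $\theta^2\widetilde A$ in a bounded family.

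On $[-1/2,1/2]$ we have $\theta^2\widetilde A=\lambda^{-1}\widehat A(\rho\,\cdot)$. Scaling back gives a factor $G_x$ of $A$ on $I_x=[x-r\rho/2,x+r\rho/2]$ such that
\begin{equation}\label{eq.mcost}
|I_x|^{-2n}\|G_x\|_{n,I_x}^2\leq\Gamma(k,n)Mr^{-2n},\qquad n=1,2,\dots,
\end{equation}
where $\Gamma(k,n)$ does not depend on $A$, $x$ or $(K_l)$.

\emph{Uniformity in $k$.} We now choose the sequence recursively so that, in addition,
\[
K_k\geq4^kK_{k-1}^2\max_{n\leq k}\Gamma(k,n)\qquad(k\geq2).
\]
Fix $n$. For the finitely many $k\leq2n+1$, \eqref{eq.mscale} with $l=2n$ bounds the right-hand side of \eqref{eq.mcost} by $4^nK_{2n}\Gamma(k,n)$. For $k\geq2n+2$, \eqref{eq.mscale} with $l=k-1$ gives first $r\leq2^kK_{k-1}/K_k$, and then
\[
Mr^{-2n}\leq2^{k-1}K_{k-1}r\leq4^kK_{k-1}^2/K_k.
\]
In this case the right-hand side of \eqref{eq.mcost} is at most $1$. Hence \eqref{eq.local} holds for integer $s$, with $N_s$ independent of $A$ and $x$. It follows for all $s>0$ from \eqref{eq.interp} and $|I_x|\leq1$. Proposition \ref{prop.patch} and the bound $|G|_0\leq B_0^{1/2}$ complete the proof.
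\end{proof}

\begin{thebibliography}{99}

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{Bo} J.-M. Bony, Sommes de carr\'es de fonctions d\'erivables, \emph{Bull. Soc. Math. France} 133 (2005), 619--639.

\bibitem{BBCP} J.-M. Bony, F. Broglia, F. Colombini and L. Pernazza, Nonnegative functions as squares or sums of squares, \emph{J. Funct. Anal.} 232 (2006), 137--147.

\bibitem{BCP} J.-M. Bony, F. Colombini and L. Pernazza, On square roots of class $C^m$ of nonnegative functions of one variable, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 9 (2010), 635--644.

\bibitem{Br} G. W. Brumfiel, \emph{Partially Ordered Rings and Semi-Algebraic Geometry}, Cambridge University Press, 1979.

\bibitem{CLR} M.-D. Choi, T. Y. Lam and B. Reznick, Real zeros of positive semidefinite forms I, \emph{Math. Z.} 171 (1980), 1--26.

\bibitem{Dj} D. \v Z. Djokovi\'c, Hermitian matrices over polynomial rings, \emph{J. Algebra} 43 (1976), 359--374.

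\bibitem{FP} C. Fefferman and D. H. Phong, On positivity of pseudo-differential operators, \emph{Proc. Natl. Acad. Sci. USA} 75 (1978), 4673--4674.

\bibitem{Gl} G. Glaeser, Racine carr\'ee d'une fonction diff\'erentiable, \emph{Ann. Inst. Fourier} 13 (1963), 203--210.

\bibitem{Ho} L. H\"ormander, The boundary problems of physical geodesy, \emph{Arch. Rational Mech. Anal.} 62 (1976), 1--52.

\bibitem{KS1} L. Korobenko and E. Sawyer, Sums of squares I: scalar functions, arXiv:2107.12840.

\bibitem{KS2} L. Korobenko and E. Sawyer, Sums of squares II: matrix functions, arXiv:2107.12505.

\bibitem{Mac} S. F. MacDonald, Sum of squares decompositions in H\"older spaces, arXiv:2309.07275.

\bibitem{Ma} J. N. Mather, On Nirenberg's proof of Malgrange's preparation theorem, in \emph{Proceedings of Liverpool Singularities Symposium I}, Lecture Notes in Math. 192, Springer, 1971, 116--120.

\bibitem{Pi} F. Pieroni, On the real algebra of Denjoy--Carleman classes, \emph{Selecta Math. (N.S.)} 13 (2007), 321--351.

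\bibitem{RS} K. Ray and J. Schmidt-Hieber, A regularity class for the roots of nonnegative functions, \emph{Ann. Mat. Pura Appl.} 196 (2017), 2091--2103.

\bibitem{Re} B. Reznick, Some concrete aspects of Hilbert's 17th problem, \emph{Contemp. Math.} 253 (2000), 251--272.

\end{thebibliography}

\end{document}
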